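\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newtheorem*{remarks}{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Qd}{\mathbb{Q}_{<\delta}}
\newcommand{\Pc}{\mathcal{P}_{\omega_1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\uB}{\Gamma^{\infty}}
\newcommand{\Hom}{\mathrm{Hom}^{*}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\wf}{\mathrm{wf}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\res}{{\restriction}}
\newcommand{\sub}{\subseteq}

\begin{document}

\title{Supercompact Cardinals Imply Sealing}
\author{Claude}
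\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a supercompact cardinal and a proper class of Woodin
cardinals imply Sealing in $V$ itself, with no collapse. Consequently
the axiom $V=\text{Ultimate }L$ is inconsistent with a supercompact
cardinal, and the Ultimate $L$ Conjecture fails if there is an
extendible cardinal. The main step is to show that, for the countable
stationary tower of supercompact height, every set in the forcing
extension lies in a countably closed forcing extension of the generic
ultrapower.
\end{abstract}

\maketitle

This paper concerns the distance between a generic ultrapower and the
forcing extension in which it is formed. Let $\delta$ be a Woodin
cardinal, let $G$ be generic for the countable stationary tower $\Qd$,
and let $j\colon V\to N\sub V[G]$ be the generic embedding. Woodin
\cite{W88,L} showed that $N$ is well-founded and closed under countable
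sequences in $V[G]$. The two models therefore have the same reals, which
leads to generic absoluteness for $L(\R)$. Beyond the reals they can
differ a great deal. Burke \cite{B}, in his study of towers of
supercompact height, showed that a precipitous tower which moves its
inaccessible height is not an element of its ultrapower. Nor need a tower
ultrapower have the same universally Baire sets as the forcing extension
(see \cite{ST2}). This is the obstacle to generic absoluteness for
$L(\uB,\R)$, where $\uB$ is the collection of all universally Baire sets.

Generic absoluteness for that model is Woodin's principle
\emph{Sealing} (Definition~\ref{def.sealing}). Woodin proved that if
$\kappa$ is supercompact and there is a proper class of Woodin cardinals,
then Sealing holds after $2^{\kappa}$ is made countable
\cite[Theorem~3.4.17]{L}. M\"uller and Sargsyan \cite{MuS} represented
$L(\uB,\R)$ as a derived model after such a collapse, and Sargsyan and
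Trang \cite{ST1} obtained the consistency of Sealing from a Woodin limit
of Woodin cardinals. All of these results produce Sealing in a forcing
extension. It has been open whether any large cardinal axiom implies
Sealing, or even that $L(\uB,\R)$ satisfies determinacy (see
\cite{MuS} and \cite[\S9.4]{Vi}). The question is decisive for inner
model theory. Canonical inner models, as presently understood, wellorder
their reals inside their own $L(\uB,\R)$, and Sealing forbids this; see
the Sealing Dichotomy in \cite{ST1}.

We show that Sealing follows from a supercompact cardinal and a proper
class of Woodin cardinals (Theorem~\ref{thm.sealing}). Hence Woodin's
axiom $V=\text{Ultimate }L$ is false if there is a supercompact cardinal
(Theorem~\ref{thm.ultimate}), and no model of the kind required by the
Ultimate $L$ Conjecture exists (Corollary~\ref{cor.conjecture}). These
results come from a theorem about the tower (Theorem~\ref{thm.generic}):
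if $\delta$ is supercompact, then arbitrarily large pieces of $j$, and
with them the tower and $G$, are generic over $N$ for countably closed
forcing. The trees witnessing that a set is universally Baire in $N$
therefore continue to work in $V[G]$.

Two earlier ideas enter the proof of Theorem~\ref{thm.generic}. The first,
from \cite{FMS} and \cite{W88}, is to meet a dense set by end extending a
countable elementary substructure. The second appears at the end of
Burke's proof of precipitousness \cite[\S6]{B}. There a substructure of a
large rank is enlarged by a substructure of $V_{\kappa+\omega}$, and
nothing further is added to $V_{\kappa+\omega}$, because $\kappa+\omega$
has cofinality $\omega$. We use these ideas to meet a dense set that
belongs to the \emph{ultrapower}. A supercompactness measure then copies
the resulting substructure below $\delta$, where it yields a condition in
the tower. The passage from Theorem~\ref{thm.generic} to Sealing uses
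methods of Woodin, as presented in \cite{L} and \cite{St}.

We work in ZFC, and all forcing is set forcing. Our general reference
for large cardinals is \cite{K}. We write $f[X]$ for the pointwise image
of $X$ under $f$, and $\R$ for $\omega^{\omega}$.

\section{The Countable Tower}

We begin with the properties of the tower that will be needed. The two
Facts below are proved in \cite[Chapter~2]{L}.

\begin{defin}
Let $X$ be a nonempty set. A set $a\sub\Pc(X)$ is \emph{stationary in
$X$} if for every $F\colon X^{<\omega}\to X$ some member of $a$ is closed
under $F$. In this case $X=\bigcup a$. For $\delta$ inaccessible, $\Qd$
consists of all such stationary sets in $V_\delta$. It is ordered by
$b\le a$ iff $\bigcup a\sub\bigcup b$ and $Z\cap\bigcup a\in a$ for all
$Z\in b$.
\end{defin}

Every condition has an extension that is stationary in $V_\beta$, for
any sufficiently large $\beta<\delta$.

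\begin{fact}\label{fact.stat}
Let $a\sub\Pc(X)$ and let $\theta$ be a sufficiently large regular
cardinal.
\begin{enumerate}
\item If $a$ is stationary in $X$, then every countable subset of
$H(\theta)$ is contained in a countable $Y\prec H(\theta)$ with
$Y\cap X\in a$.
\item If some $Y\prec H(\theta)$ has $a,X\in Y$ and $Y\cap X\in a$, then
$a$ is stationary in $X$.
\end{enumerate}
\end{fact}

\begin{fact}[Woodin]\label{fact.tower}
Let $\delta$ be Woodin, let $G\sub\Qd$ be generic, and let
$j\colon V\to N$ be the generic ultrapower.
\begin{enumerate}
\item $N$ is well-founded (we take it to be transitive) and closed under
countable sequences in $V[G]$, and $j(\omega_1)=\delta=\omega_1^{V[G]}$.
\item If $X\in V_\delta$ is nonempty and $a\sub\Pc(X)$ is in $V$, then
$j[X]\in j(a)$ iff $a\in G$ and $\bigcup a=X$.
\item Every element of $N$ is $j(f)(j[V_\gamma])$ for some infinite
$\gamma<\delta$ and some $f\in V$ with domain $\Pc(V_\gamma)$.
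\item If $\delta$ is also a limit of Woodin cardinals, then
$G\cap V_\alpha$ is $V$-generic for $\Q_{<\alpha}$ for unboundedly many
$\alpha<\delta$.
\end{enumerate}
\end{fact}

Once $\delta$ is fixed, a \emph{small} extension is an extension by a
poset of rank less than $\delta$.

\begin{lemma}\label{lem.small}
Let $\delta$ be a Woodin limit of Woodin cardinals and let $G\sub\Qd$ be
generic. Every $\omega$-sequence of elements of $V$ that lies in $V[G]$
lies in $V[x]$ for some real $x\in V[G]$. For every real $x\in V[G]$,
$V[x]$ is a small extension of $V$.
\end{lemma}

\begin{proof}
Let $\langle v_n:n<\omega\rangle$ be such a sequence. Then
$\langle j(v_n):n<\omega\rangle$ is in $N$, say it is
$j(f)(j[V_\gamma])$. By Fact~\ref{fact.tower}(2), $v_n$ is the unique $v$
such that $\{Z\in\Pc(V_\gamma):f(Z)(n)=v\}$ is stationary in $V_\gamma$
and belongs to $G$. So the sequence is in $V[G\cap V_\alpha]$ for any
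$\alpha>\gamma+2$ as in Fact~\ref{fact.tower}(4). Applied to a real, this
gives the second assertion. The first follows because $V_\alpha$ is
countable in $V[G]$, so that $G\cap V_\alpha$ is coded by a real.
\end{proof}

\section{Large Cardinals}

A cardinal $\delta$ which is $2^{\delta}$-supercompact is Woodin, and it
is a limit of Woodin cardinals and of ${<}\delta$-strong cardinals (see
\cite{MS} and \cite[\S26]{K}). Supercompact cardinals and Woodin
cardinals are preserved by forcing of smaller size.

In this section $\eta>\delta$ is an ordinal of cofinality $\omega$, and
$\delta$ is $|V_\eta|$-supercompact. Fix a $\delta$-complete normal fine
ultrafilter $\mu$ on $\cP_\delta(V_\eta)$, and a regular cardinal
$\theta>|V_{\eta+\omega}|$. Let
\[
\cS=\{s\in\cP_\delta(V_\eta): s\prec V_\eta,\ \delta\in s,\text{ and }
V_\gamma\sub s\text{ for all }\gamma\in s\cap\delta\}.
\]
If $i$ is the ultrapower map of $\mu$ then $i[V_\eta]\in i(\cS)$, so
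$\cS\in\mu$.

We need two ways of enlarging a countable substructure of $H(\theta)$.
The first is the argument from \cite[\S6]{B} mentioned above. It is the
only place where the cofinality of $\eta$ is used.

\begin{lemma}\label{lem.cofinal}
Let $Y\prec H(\theta)$ be countable with $\eta\in Y$, and let
$X\prec V_\eta$ be countable with $Y\cap V_\eta\sub X$. Then there is a
countable $Y'\prec H(\theta)$ such that $Y\sub Y'$ and
$Y'\cap V_\eta=X$.
\end{lemma}

\begin{proof}
Let
\[
Y'=\{f(x):f\in Y\text{ is a function with domain }V_\eta,\ x\in X\}.
\]
The constant functions and the identity show that $Y\cup X\sub Y'$.

Suppose $H(\theta)\models\exists y\,\varphi(y,f_1(x_1),\dots,f_n(x_n))$,
with each $f_m\in Y$ and $x_m\in X$. In $H(\theta)$ there is a function
$f$ on $V_\eta$ which assigns to each tuple $\langle z_1,\dots,z_n\rangle$
a witness to $\exists y\,\varphi(y,f_1(z_1),\dots,f_n(z_n))$, whenever
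one exists. By elementarity there is such an $f$ in $Y$. Since
$\langle x_1,\dots,x_n\rangle\in X$, there is a witness in $Y'$. Hence
$Y'\prec H(\theta)$.

Now suppose $f(x)\in V_\eta$, with $f\in Y$ and $x\in X$. Since
$\eta\in Y$ has cofinality $\omega$, $Y\cap\eta$ is cofinal in $\eta$.
Choose $\xi\in Y\cap\eta$ with $x,f(x)\in V_\xi$. Then
$f_0=f\cap(V_\xi\times V_\xi)$ belongs to $Y\cap V_\eta\sub X$, and so
$f(x)=f_0(x)\in X$.
\end{proof}

The second is the usual way of adding a seed for a normal measure.

\begin{lemma}\label{lem.seed}
Let $Y\prec H(\theta)$ be countable with $\delta,\eta,\mu\in Y$. Then
there are $s\in\cS$ and a countable $Y'\prec H(\theta)$ such that
$Y\cup\{s\}\sub Y'$ and $Y'\cap s=Y\cap V_\eta$.
\end{lemma}

\begin{proof}
Choose $s\in\bigcap(\mu\cap Y)$. Then $s\in\cS$, and
$Y\cap V_\eta\sub s$ by fineness. Let
\[
Y'=\{f(s):f\in Y\text{ is a function with domain }\cP_\delta(V_\eta)\}.
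\]
As in Lemma~\ref{lem.cofinal}, $Y\cup\{s\}\sub Y'\prec H(\theta)$.

Suppose $f\in Y$ and $f(s)\in s$. The set $\{t:f(t)\in t\}$ belongs to
$Y$ and has $s$ as an element, so it belongs to $\mu$. By normality there
is $x\in V_\eta$ with $\{t:f(t)=x\}\in\mu$. This $x$ is in $Y$ by
elementarity. So $\{t:f(t)=x\}\in\mu\cap Y$, and
$f(s)=x\in Y\cap V_\eta$.
\end{proof}

\section{Universally Baire Sets}

The material in this section is known in substance. References for the
Facts are \cite{FMW}, \cite[Chapter~3]{L} and \cite{St}.

A pair $(T,U)$ of trees on $\omega\times\mathrm{Ord}$ is
\emph{$\lambda$-complementing} if the projections $p[T]$ and $p[U]$
partition the reals in every extension by a poset of size at most
$\lambda$. It suffices to check this for $\Col(\omega,\lambda)$. We use
freely that the statements $x\in p[T]$ and $p[T]\cap p[U]=\emptyset$ are
absolute between transitive models of ZFC.

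A set $A\sub\R$ is \emph{universally Baire} if for every $\lambda$ there
is a $\lambda$-complementing pair $(T,U)$ with $A=p[T]$. If $h$ is
generic for a poset of size at most $\lambda$, then $A_h=p[T]^{V[h]}$
does not depend on the pair. We write $\uB_g$ and $\R_g$ for the
universally Baire sets and the reals of $V[g]$.

\begin{defin}[Woodin; see \cite{ST1,MuS}]\label{def.sealing}
\emph{Sealing} is the conjunction of the following.
\begin{enumerate}
\item For every generic $g$, $L(\uB_g,\R_g)\models\AD^{+}$ and
$\cP(\R_g)\cap L(\uB_g,\R_g)=\uB_g$.
\item For every generic $g$ and every $V[g]$-generic $h$, there is an
elementary embedding $L(\uB_g,\R_g)\to L(\uB_{g*h},\R_{g*h})$ which sends
each $A\in\uB_g$ to $A_h$.
\end{enumerate}
\end{defin}

A \emph{$\gamma$-complete homogeneity system} on an ordinal $\zeta$,
where $\gamma$ is uncountable, is a sequence
$\bar\mu=\langle\mu_r:r\in\omega^{<\omega}\rangle$ such that $\mu_r$ is a
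$\gamma$-complete ultrafilter on $\zeta^{|r|}$ and $\mu_{r'}$ projects to
$\mu_r$ whenever $r\sub r'$. A \emph{thread} through a sequence of sets
$A_n\sub\zeta^n$ is a $u\in\zeta^\omega$ with $u\res n\in A_n$ for all
$n$. Let $\wf(\bar\mu)$ be the set of reals $x$ such that every sequence
of sets $A_n\in\mu_{x\res n}$ has a thread.

\begin{fact}\label{fact.hom}
\begin{enumerate}
\item {\rm(Levy--Solovay)} Let $g$ be generic for a poset of size less
than $\gamma$. The $\gamma$-complete ultrafilters on $\zeta^n$ in $V[g]$
are exactly those generated by $\gamma$-complete ultrafilters of $V$.
Every ordinal-valued function on $\zeta^n$ in $V[g]$ agrees with a
function in $V$ almost everywhere with respect to such an ultrafilter.
\item {\rm(Martin--Solovay)} If $\bar\mu$ is a $\gamma$-complete
homogeneity system, then there are trees $T,U$ such that
$p[T]=\wf(\bar\mu)=\R\setminus p[U]$ holds in every extension by a poset
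of size less than $\gamma$. Here $\bar\mu$ is identified with the system
it generates in the extension.
\item {\rm(Martin--Steel, Woodin)} If there is a proper class of Woodin
cardinals, then for every $A\in\uB$ and every $\gamma$ there is a
$\gamma$-complete homogeneity system $\bar\mu$ with $A=\wf(\bar\mu)$.
\end{enumerate}
\end{fact}

Let $\delta$ be inaccessible, let $K\sub\Col(\omega,{<}\delta)$ be
generic, and let $\R^*=\R^{V[K]}$. Then $\Hom$ is the collection of sets
$p[T]\cap\R^*$ where, for some $x\in\R^*$, $T$ belongs to a pair
$(T,U)\in V[x]$ that is $\lambda$-complementing in $V[x]$ for all
$\lambda<\delta$. Notice that $\Hom$ depends only on $V$, $\delta$ and
$\R^*$. The model $L(\Hom,\R^*)$ is the \emph{derived model} of $V$ at
$\delta$.

\begin{fact}[Woodin]\label{fact.dm}
Let $\delta$ be inaccessible.
\begin{enumerate}
\item If $\delta$ is a limit of Woodin cardinals and of
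${<}\delta$-strong cardinals, then $L(\Hom,\R^*)$ satisfies $\AD^+$ and
$\AD_\R$, and its sets of reals are exactly the members of $\Hom$.
\item Suppose $V[G]$ is a generic extension in which $\delta=\omega_1$
and every real lies in a small extension of $V$. Then in some further
extension there is a $V$-generic $K\sub\Col(\omega,{<}\delta)$ with
$\R^{V[K]}=\R^{V[G]}$.
\end{enumerate}
\end{fact}

By Lemma~\ref{lem.small}, part (2) applies when $G\sub\Qd$ and $\delta$
is supercompact. So we may speak of $\Hom$ for $\R^*=\R^{V[G]}$.

\begin{lemma}\label{lem.homstar}
Assume $\delta$ is supercompact and there is a proper class of Woodin
cardinals. If $G\sub\Qd$ is generic, then $\uB_G=\Hom$.
\end{lemma}

\begin{proof}
For every real $x\in V[G]$, $V[G]$ is an extension of $V[x]$ by a poset
of size at most $\delta$.

Let $A\in\uB_G$. In $V[G]$ write $A=\wf(\bar\mu)$, where $\bar\mu$ is
$\delta^+$-complete. Each $\mu_r\cap V$ is in $V$. By
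Lemma~\ref{lem.small} the sequence of these ultrafilters is in $V[x]$ for
some real $x$, and there it generates a $\delta^+$-complete homogeneity
system. Fact~\ref{fact.hom}(2), applied in $V[x]$, shows that
$A\in\Hom$.

Conversely, let $(T,U)\in V[x]$ witness that $A\in\Hom$, and let
$\lambda>\delta$ be a cardinal. In $V[x]$ take an embedding
$i\colon V[x]\to M$ witnessing that $\delta$ is $\lambda$-supercompact.
The pair $(i(T),i(U))$ is $\lambda$-complementing in $M$. Since $M$
contains all nice $\Col(\omega,\lambda)$-names for reals, the pair is
$\lambda$-complementing in $V[x]$, and hence in $V[G]$. We have
$p[T]\sub p[i(T)]$ and $p[U]\sub p[i(U)]$. Every real of $V[G]$ is in a
small extension of $V[x]$, and so is in $p[T]\cup p[U]$. Therefore
$A=p[i(T)]^{V[G]}$. As $\lambda$ was arbitrary, $A\in\uB_G$.
\end{proof}

The next lemma will be applied both to the generic ultrapower and to an
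ultrapower by a supercompactness measure.

\begin{lemma}\label{lem.transfer}
Assume there is a proper class of Woodin cardinals. Let $V[g]$ be an
extension by a poset of size at most $\rho$, and let $k\colon V\to M$ be
an elementary embedding into a transitive class, definable in $V[g]$.
Suppose that
\begin{enumerate}
\item every element of $M$ is $k(f)(y)$ for some $f\in V$ with
$|\dom(f)|\le\rho$ and some $y\in k(\dom(f))$;
\item $M'\sub V[g]$ is either $M$ or an extension of $M$ by a poset of
size at most $k(\rho)$ in $M$, and $M'$ is closed under countable
sequences in $V[g]$.
\end{enumerate}
Then every $A\in\uB_g$ belongs to $M'$ and is universally Baire in $M'$.
\end{lemma}

\begin{proof}
Let $\gamma>\rho$ be regular. In $V[g]$ write $A=\wf(\bar\mu)$, where
$\bar\mu$ is a $\gamma$-complete system on $\zeta$. Let
$\nu_r=\mu_r\cap V\in V$. The sequence
$\langle k(\nu_r):r\in\omega^{<\omega}\rangle$ is in $M'$, and there it
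generates a $k(\gamma)$-complete homogeneity system $\bar\sigma$. By
Fact~\ref{fact.hom}(2) it is enough to show that
$A=\wf(\bar\sigma)^{M'}$.

Suppose $x\in A$ and $B_n\in\sigma_{x\res n}$ for $n<\omega$. Shrinking
$B_n$, we may assume that $B_n\in k(\nu_{x\res n})$. Write
$B_n=k(f_n)(y_n)$ as in (1), with every value of $f_n$ in
$\nu_{x\res n}$. Let $A_n$ be the intersection of the values of $f_n$.
Then $A_n\in\nu_{x\res n}$ and $k(A_n)\sub B_n$. If $u\in V[g]$ is a
thread through the $A_n$, then $k\circ u$ is in $M'$ and is a thread
through the $B_n$. So $x\in\wf(\bar\sigma)^{M'}$.

Suppose $x\notin A$. Choose sets in the ultrafilters $\mu_{x\res n}$ with
no thread, and take the rank function of the tree of attempts to build
one. This gives functions $F_n\colon\zeta^n\to\mathrm{Ord}$ such that
\[
C_{n+1}=\{v\in\zeta^{n+1}:F_{n+1}(v)<F_n(v\res n)\}\in\mu_{x\res(n+1)}
\]
for all $n$. By Fact~\ref{fact.hom}(1) we may take each $F_n$, and hence
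each $C_{n+1}$, in $V$. The sequence of the sets $k(C_{n+1})$ is in $M'$.
It has no thread, since a thread $u$ would give a decreasing sequence of
ordinals $k(F_n)(u\res n)$. So $x\notin\wf(\bar\sigma)^{M'}$.
\end{proof}

\section{Forcing over the Generic Ultrapower}

We now come to the main step. The poset we use orders countable
substructures by end extension, a relation familiar from the study of
Chang's Conjecture (see \cite[Chapter~XII]{Sh}).

\begin{defin}
For a limit ordinal $\eta>\delta$, let $\E_\eta$ be the set of countable
$X\prec V_\eta$ with $\delta\in X$. Put $X'\le X$ iff $X\sub X'$ and
$X'\cap V_\gamma=X\cap V_\gamma$ for all $\gamma\in X\cap\delta$.
\end{defin}

The union of a descending $\omega$-sequence is a lower bound for it, so
$\E_\eta$ is countably closed.

\begin{thm}\label{thm.generic}
Assume $\eta>\delta$ has cofinality $\omega$ and $\delta$ is
$|V_\eta|$-supercompact. Let $G\sub\Qd$ be generic and let
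$j\colon V\to N$ be the generic ultrapower. Then in $V[G]$ there is an
$N$-generic filter $H\sub j(\E_\eta)$ with $\bigcup H=j[V_\eta]$.

Moreover $N[H]$ contains $j\res V_\eta$, $G$, and every subset of $V_\xi$
in $V[G]$, for every $\xi<\eta$.
\end{thm}

\begin{proof}
Throughout the proof $V_\xi$ denotes the rank initial segment of the
ground model. Fix $\mu$, $\theta$ and $\cS$ as in Section~2.

Working in $V[G]$, call a set $t$ \emph{full} if $t$ is countable,
$t\prec V_\eta$, $\delta\in t$, and $V_\gamma\sub t$ for all
$\gamma\in t\cap\delta$. Since $\delta=\omega_1^{V[G]}$, every $s\in\cS$
is full. For the same reason each $V_\gamma$ with $\gamma<\delta$ is
countable in $V[G]$, so every countable subset of $V_\eta$ is contained
in a full set. Let
\[
H=\{j[t]:t\text{ is full}\}.
\]
Clearly $H\in V[G]$ and $\bigcup H=j[V_\eta]$.

\begin{claim}
$H$ is a filter on $j(\E_\eta)$.
\end{claim}

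\begin{proof}[Proof of Claim]
Let $t$ be full. By the closure of $N$, the set $j[t]$ belongs to $N$ and
is countable there. It is elementary in $j(V_\eta)$ and contains
$j(\delta)$, so $j[t]\in j(\E_\eta)$. The elements of
$j[t]\cap j(\delta)$ are the ordinals $j(\gamma)$ for
$\gamma\in t\cap\delta$, and for these
\[
j[t]\cap j(V_\gamma)=j[V_\gamma].
\]
Hence $j[t']\le j[t]$ whenever $t\sub t'$ are both full. So any two
elements of $H$ have a common extension in $H$.

Suppose $j[t]\le X$ in $j(\E_\eta)$. Then $X=j[t_0]$ for some
$t_0\sub t$, and $\delta\in t_0\prec V_\eta$. For
$\gamma\in t_0\cap\delta$ we have
$X\cap j(V_\gamma)=j[t]\cap j(V_\gamma)=j[V_\gamma]$, so
$V_\gamma\sub t_0$. Thus $t_0$ is full and $X\in H$.
\end{proof}

For $s\in\cS$ let $\bar s$ be the transitive collapse of $s$, and let
$e_s\colon\bar s\to s$ be the inverse of the collapsing map. Then
$\bar s\in V_\delta$. If $V_\beta\sub s$, then $V_\beta\sub\bar s$ and
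$e_s$ is the identity on $V_\beta$. The next claim is proved in $V$.

\begin{claim}
Let $\omega\le\gamma<\delta$, and let $f$ assign to each
$Z\in\Pc(V_\gamma)$ a dense subset $f(Z)$ of $\E_\eta$. Then there are
densely many $b\in\Qd$ for which there is $s\in\cS$ such that
$V_\gamma\sub s$, $\bigcup b=\bar s$, and
\begin{equation}\label{eq.meet}
e_s[Z]\in f(Z\cap V_\gamma)\qquad\text{for all }Z\in b.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim]
Let $a\in\Qd$. We may assume that $\bigcup a=V_\beta$, where
$\gamma\le\beta<\delta$. Choose a countable $Y_0\prec H(\theta)$ with
$a,f,\beta,\gamma,\delta,\eta,\mu\in Y_0$ and $Y_0\cap V_\beta\in a$.

The set $Y_0\cap V_\eta$ is a condition in $\E_\eta$, and
$f(Y_0\cap V_\gamma)$ is dense. So we may choose
\[
X\le Y_0\cap V_\eta\quad\text{with}\quad X\in f(Y_0\cap V_\gamma).
\]
Since $\beta\in Y_0\cap\delta$, we have $X\cap V_\beta=Y_0\cap V_\beta$.
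By Lemma~\ref{lem.cofinal} there is a countable $Y_1\prec H(\theta)$ with
$Y_0\sub Y_1$ and $Y_1\cap V_\eta=X$. By Lemma~\ref{lem.seed} there are
$s\in\cS$ and a countable $Y_2\prec H(\theta)$ with
$Y_1\cup\{s\}\sub Y_2$ and
\[
Y_2\cap s=X.
\]
In particular $\beta\in s$, so $V_\beta\sub s$. Let
\[
b=\{Z\in\Pc(\bar s):Z\cap V_\beta\in a\text{ and }
e_s[Z]\in f(Z\cap V_\gamma)\}.
\]
Then $b\in V_\delta$. The sets $\bar s$, $e_s$ and $b$ are definable from
elements of $Y_2$, so they belong to $Y_2$.

Let $Z=Y_2\cap\bar s$. Since $e_s\in Y_2$ is a bijection,
$e_s[Z]=Y_2\cap s=X$. Also
\[
Z\cap V_\beta=Y_2\cap V_\beta=X\cap V_\beta=Y_0\cap V_\beta\in a,
\]
and therefore $Z\cap V_\gamma=Y_0\cap V_\gamma$. So $Z\in b$. By
Fact~\ref{fact.stat}(2), $b$ is stationary in $\bar s$. Thus $b$ is a
condition, $b\le a$, and \eqref{eq.meet} holds.
\end{proof}

Now let $D\in N$ be dense in $j(\E_\eta)$. Write $D=j(f)(j[V_\gamma])$ as
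in Fact~\ref{fact.tower}(3). Replacing each value of $f$ that is not a
dense subset of $\E_\eta$ by $\E_\eta$ does not change $D$, so we may
assume that Claim~2 applies to $f$. Take $b\in G$ and $s\in\cS$ as in
that claim. Then $j[\bar s]\in j(b)$. Applying $j$ to \eqref{eq.meet}
gives
\[
j(e_s)\bigl[\,j[\bar s]\,\bigr]\in j(f)\bigl(j[\bar s]\cap
j(V_\gamma)\bigr).
\]
The set on the left is $j[s]$, and the set on the right is
$j(f)(j[V_\gamma])=D$. Since $s$ is full, $j[s]\in H\cap D$. So $H$ is
$N$-generic.

It remains to prove the last assertion. The model $N[H]$ contains
$j[V_\eta]$. The transitive collapse of this set is $V_\eta$, and the
inverse of the collapsing map is $j\res V_\eta$. So $V_\eta$ and
$j\res V_\eta$ are in $N[H]$, and hence so is
\[
G=\{a\in\Qd:j[\textstyle\bigcup a]\in j(a)\}.
\]
Finally, let $\xi<\eta$ and let $\tau$ be a name for a subset of $V_\xi$.
The relation $\{(x,a)\in V_\xi\times\Qd:a\Vdash\check x\in\tau\}$ belongs
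to $V_\eta$, and $\tau^G$ is computed from this relation and $G$. So
$\tau^G\in N[H]$.
\end{proof}

\begin{cor}\label{cor.ub}
Assume $\delta$ is supercompact. Let $G\sub\Qd$ be generic and let $N$ be
the generic ultrapower. Then every set that is universally Baire in $N$
is universally Baire in $V[G]$.
\end{cor}

\begin{proof}
Let $A$ be universally Baire in $N$ and let $\lambda>\delta$ be a
cardinal. Apply Theorem~\ref{thm.generic} with $\eta=\lambda+\omega$ to
get $H$. Choose trees $T,U\in N$ with $A=p[T]^N$ whose projections
partition the reals in every extension of $N$ by
$j(\E_\eta)\times\Col(\omega,\lambda)$. These trees are in $V[G]$, and
$A=p[T]^{V[G]}$ because $N$ and $V[G]$ have the same reals.

Let $h\sub\Col(\omega,\lambda)$ be $V[G]$-generic. Since $N[H]\sub V[G]$,
$h$ is also $N[H]$-generic. Every real $x\in V[G][h]$ has a name in
$V[G]$ which is coded by a subset of
$\omega\times\omega\times\Col(\omega,\lambda)\sub V_\lambda$. By
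Theorem~\ref{thm.generic} this name is in $N[H]$. So $x\in N[H][h]$, and
therefore $x$ belongs to exactly one of $p[T]$ and $p[U]$. Thus $(T,U)$
is $\lambda$-complementing in $V[G]$.
\end{proof}

\begin{thm}\label{thm.tower}
Assume $\delta$ is supercompact and there is a proper class of Woodin
cardinals. Let $G\sub\Qd$ be generic and let $j\colon V\to N$ be the
generic ultrapower. Then
\[
j(\uB)=\uB_G=\Hom .
\]
So $j$ restricts to an elementary embedding of $L(\uB,\R)$ into a derived
model of $V$ at $\delta$. It sends each $A\in\uB$ to $A_G$.
\end{thm}

\begin{proof}
Corollary~\ref{cor.ub} gives $j(\uB)\sub\uB_G$. Lemma~\ref{lem.transfer},
with $k=j$, $M'=M=N$ and $\rho=\delta$, gives the reverse inclusion.
Lemma~\ref{lem.homstar} gives $\uB_G=\Hom$.

Let $(T,U)$ be a $\delta$-complementing pair with $A=p[T]$. In $V[G]$ we
have $p[T]\sub p[j(T)]$ and $p[U]\sub p[j(U)]$. The sets $p[T]$ and
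$p[U]$ cover the reals, while $p[j(T)]$ and $p[j(U)]$ are disjoint. Hence
$j(A)=p[j(T)]=p[T]=A_G$.
\end{proof}

\begin{remarks}
1. Theorem~\ref{thm.generic} does not say that $V[G]$ is a generic
extension of $N$, which is impossible by \cite{HKP}. The poset grows with
$\eta$, and no single $N[H]$ is all of $V[G]$.

2. The first case of Theorem~\ref{thm.generic} is $\eta=\delta+\omega$.
So if $\delta$ is only $|V_{\delta+\omega}|$-supercompact, the proof of
Corollary~\ref{cor.ub} still shows that each universally Baire set of $N$
has a $|V_{\delta+n}|$-complementing pair in $V[G]$, for every
$n<\omega$.
\end{remarks}

\section{Proof of Sealing}

\begin{thm}\label{thm.sealing}
Assume there is a supercompact cardinal and a proper class of Woodin
cardinals. Then Sealing holds. Moreover $L(\uB_g,\R_g)\models\AD_\R$ for
every generic $g$.
\end{thm}

We first reduce clause (2) of Sealing to a statement about sharps. There
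is a proper class of measurable cardinals, so $(\uB_g,\R_g)^{\#}$ exists
in each $V[g]$. It is the theory, in $L(\uB_g,\R_g)$, of the set $\uB_g$,
the elements of $\uB_g\cup\R_g$, and an increasing $\omega$-sequence of
Silver indiscernibles. Every sufficiently large cardinal is such an
indiscernible. Every element of $L(\uB_g,\R_g)$ is definable from
$\uB_g$, finitely many elements of $\uB_g\cup\R_g$, and finitely many
indiscernibles.

Call a pair $(g,h)$ of successive generics \emph{good} if the following
hold.
\begin{enumerate}
\item[(a)] $L(\uB_g,\R_g)$ satisfies $\AD^+$ and $\AD_\R$, and its sets
of reals are exactly the members of $\uB_g$.
\item[(b)] The map which fixes each real and sends each $A\in\uB_g$ to
$A_h$ carries $(\uB_g,\R_g)^{\#}$ into $(\uB_{g*h},\R_{g*h})^{\#}$.
\end{enumerate}
If (b) holds, then the map extends to an elementary embedding of
$L(\uB_g,\R_g)$ into $L(\uB_{g*h},\R_{g*h})$, by sending the $\xi$th
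indiscernible to the $\xi$th indiscernible. So it suffices to show that
every pair is good.

\begin{lemma}\label{lem.good}
Assume $\delta$ is supercompact and there is a proper class of Woodin
cardinals. If $g*h$ is generic for a poset in $V_\delta$, then $(g,h)$ is
good.
\end{lemma}

\begin{proof}
Let $W=V[g]$ and $W'=V[g][h]$. In both models $\delta$ is supercompact
and there is a proper class of Woodin cardinals. Theorem~\ref{thm.tower}
and Fact~\ref{fact.dm}(1), applied in $W$, give (a).

For (b), let $\varphi$ be a formula, let $\vec A$ be a finite sequence
from $\uB_g$, let $\vec x$ be a finite sequence from $\R_g$, and let
$\vec\kappa$ be a finite increasing sequence of inaccessible cardinals
above $\delta$. The generic embedding given by the tower $\Qd$ of $W$
fixes $\vec x$ and $\vec\kappa$. So by Theorem~\ref{thm.tower} in $W$ and
the homogeneity of $\Col(\omega,{<}\delta)$,
\[
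L(\uB_g,\R_g)\models\varphi(\uB_g,\vec A,\vec x,\vec\kappa)
\]
if and only if for some, equivalently for every, $W$-generic
$K\sub\Col(\omega,{<}\delta)$,
\begin{equation}\label{eq.dm}
L(\Hom,\R^*)\models\varphi(\Hom,\vec A_K,\vec x,\vec\kappa).
\end{equation}
Here the derived model is formed over $W$. The same equivalence holds
for $W'$, with $\vec A_h$ in place of $\vec A$.

Let $K'\sub\Col(\omega,{<}\delta)$ be $W'$-generic. Since $W'$ is a small
extension of $W$, there is a $W$-generic $K\sub\Col(\omega,{<}\delta)$
with $W[K]=W'[K']$. So the two collapses have the same set of reals
$\R^*$. Some real $y\in\R^*$ codes $h$, and $W[x,y]=W'[x,y]$ for every
$x\in\R^*$. A pair that is $\lambda$-complementing for all
$\lambda<\delta$ remains so in small extensions. Hence $\Hom$ is the same
whether it is formed over $W$ or over $W'$. Finally $(A_h)_{K'}=A_K$ for
each $A\in\uB_g$, since both sets are computed from any
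$\delta$-complementing pair for $A$ in $W$.

Thus \eqref{eq.dm} is the same statement for $W$ and for $W'$. This
proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.sealing}]
Let $\delta$ be supercompact, and let $g*h$ be generic for an arbitrary
two-step iteration $\mathbb{P}$. In any model of ZFC the collection of
sets $p[T]$, for $(T,U)$ a $\lambda$-complementing pair, decreases with
$\lambda$. It is therefore equal to $\uB$ for all large $\lambda$. Choose
a regular $\lambda>\delta$ that is this large in both $V[g]$ and
$V[g][h]$, with $\mathbb{P}\in H(\lambda)$. Let $i\colon V\to M$ be the
ultrapower by a normal fine measure on $\cP_\delta(\lambda)$. Then $M[g]$
is closed under $\lambda$-sequences in $V[g]$, and $M[g][h]$ is closed
under $\lambda$-sequences in $V[g][h]$.

We claim that $V[g]$ and $M[g]$ have the same universally Baire sets. By
Lemma~\ref{lem.transfer}, with $k=i$, $M'=M[g]$ and
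$\rho=|\cP_\delta(\lambda)|$, every universally Baire set of $V[g]$ is
universally Baire in $M[g]$. Conversely, the two models have the same
nice $\Col(\omega,\lambda)$-names for reals. So a pair that is
$\lambda$-complementing in $M[g]$ is $\lambda$-complementing in $V[g]$,
and its projections are universally Baire in $V[g]$ by the choice of
$\lambda$. This proves the claim.

The same argument shows that $V[g][h]$ and $M[g][h]$ have the same
universally Baire sets. For $A\in\uB_g$ the set $A_h$ is the same in both
models, since it is computed from any $\lambda$-complementing pair for
$A$ in $M[g]$.

In $M$ the cardinal $i(\delta)$ is supercompact, there is a proper class
of Woodin cardinals, and $\mathbb{P}$ has rank less than $i(\delta)$. By
Lemma~\ref{lem.good}, applied in $M$, the pair $(g,h)$ is good over $M$.
We have just seen that the models and the map mentioned in (a) and (b)
are the same over $V$ as over $M$. Sharps are absolute, so $(g,h)$ is
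good over $V$.
\end{proof}

\begin{cor}\label{cor.countable}
Assume there is a supercompact cardinal and a proper class of Woodin
cardinals. Then no wellordering of the reals belongs to $L(\uB,\R)$, and
only countably many reals are ordinal definable in some $L(A,\R)$ with
$A\in\uB$.
\end{cor}

\begin{proof}
The model $L(\uB,\R)$ satisfies $\AD^+$, so in it every wellorderable set
of reals is countable. By Wadge's lemma, $L(A,\R)$ is determined by the
Wadge rank of $A$. Hence a real that is ordinal definable in $L(A,\R)$ is
ordinal definable in $L(\uB,\R)$, and there are only countably many such
reals.
\end{proof}

\section{Ultimate $L$}

The following axiom was proposed by Woodin as a description of the
canonical inner model for a supercompact cardinal.

\begin{defin}[{\cite[Definition~7.14]{W17}}]
$V=\text{Ultimate }L$ is the conjunction of the following.
\begin{enumerate}
\item There is a proper class of Woodin cardinals.
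\item For every $\Sigma_2$ sentence $\varphi$ that is true in $V$, there
is $A\in\uB$ such that $\HOD^{L(A,\R)}\models\varphi$.
\end{enumerate}
\end{defin}

We need one of its basic consequences, the one from which Woodin derives
the Continuum Hypothesis.

\begin{fact}[Woodin {\cite[\S7]{W17}}]\label{fact.ultimate}
If $V=\text{Ultimate }L$, then for every real $x$ there is $A\in\uB$ such
that $x\in\HOD^{L(A,\R)}$.
\end{fact}

\begin{thm}\label{thm.ultimate}
If there is a supercompact cardinal, then $V\ne\text{Ultimate }L$.
\end{thm}

\begin{proof}
The axiom includes a proper class of Woodin cardinals. So if it held,
Corollary~\ref{cor.countable} and Fact~\ref{fact.ultimate} would make the
set of all reals countable.
\end{proof}

The \emph{Ultimate $L$ Conjecture} \cite[\S7]{W17} asserts that if
$\delta$ is extendible, then there is a suitably definable weak extender
model for the supercompactness of $\delta$ which satisfies
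$V=\text{Ultimate }L$. A weak extender model for the supercompactness of
$\delta$ is in particular an inner model of ZFC in which $\delta$ is
supercompact. Applying Theorem~\ref{thm.ultimate} inside it gives the
following.

\begin{cor}\label{cor.conjecture}
No weak extender model for the supercompactness of a cardinal satisfies
$V=\text{Ultimate }L$. Hence the Ultimate $L$ Conjecture fails if there
is an extendible cardinal, and it is not provable in ZFC unless ZFC
refutes the existence of extendible cardinals.
\end{cor}

\begin{remarks}
1. These results do not show that $V=\text{Ultimate }L$ is inconsistent by
itself, and we draw no conclusion about the HOD Conjecture or the
$\Omega$ Conjecture.

2. We do not know whether a strongly compact cardinal can replace the
supercompact cardinal in Theorem~\ref{thm.sealing}. Normality of the
measure is used in Lemma~\ref{lem.seed}.
\end{remarks}

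\end{document}
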